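\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=24mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RS}{\overline{\C}}
\newcommand{\E}{\mathsf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Weighted residual polynomials on rectifiable sets]{Weighted residual polynomials on systems of rectifiable arcs and curves}
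\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Szeg\H{o}--Widom asymptotics for weighted Chebyshev and residual polynomials on every finite union of rectifiable arcs and curves, for all upper semicontinuous weights in the Szeg\H{o} class. This solves Widom's problem for systems containing arcs. For connected sets the limit of the Widom factors is an explicit entropy integral, which proves a conjecture of Buchecker, Eichinger, and Zinchenko. The asymptotic formula can fail without rectifiability. We show, however, that the Widom factors of all continua are bounded by one absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\E\subset\C$ is a finite union of continua, a continuum being a compact connected set with more than one point. We write $\Omega$ for the unbounded component of $\RS\setminus\E$, $\|\cdot\|_\E$ for the supremum norm, and $\cP_n$ for the polynomials of degree at most $n$. A \emph{weight} is an upper semicontinuous function $w:\E\to[0,\infty)$. For $z_0\in\Omega$, let
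\begin{equation}\label{tn}
 t_n:=\inf\bigl\{\|wP\|_\E: P\in\cP_n,\ P(z_0)=1\bigr\},
\end{equation}
where $P(\infty)$ stands for the coefficient of $z^n$. If $w$ is positive at infinitely many points, then $t_n>0$ and there is a unique minimizer $T_n$; see \cite{BEZ}. We call $R_n:=T_n/t_n$ the \emph{weighted residual polynomial}. For $z_0=\infty$, $T_n$ is the \emph{weighted Chebyshev polynomial}.

The size of $t_n$ is governed by potential theory. Let $g=g_\Omega(\cdot,\infty)$ be the Green's function, $\omega(z,\cdot)$ the harmonic measure of $\Omega$, and $\mu_\E=\omega(\infty,\cdot)$ the equilibrium measure. The \emph{Widom factors} are
\[
 \cW_n(\E,w,z_0):=\begin{cases} t_n\,e^{ng(z_0)},& z_0\neq\infty,\\ t_n/\Cp(\E)^n,& z_0=\infty.\end{cases}
\]
We abbreviate them by $\cW_n$, and write $\cW_n(\E)$ when $w\equiv1$ and $z_0=\infty$. Put $b:=\exp(-g-i\widetilde g)$. This function is multi-valued, with a character $\chi_\E$ of the fundamental group of $\Omega$. Such functions are regarded as functions on the universal cover, with a base point over $z_0$. We normalize $b$ by $b(z_0)>0$, or by $zb(z)\to\Cp(\E)$ if $z_0=\infty$, so that
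\[
 (b^nR_n)(z_0)=1/\cW_n .
\]

Widom \cite{Widom} described the asymptotics of $b^nR_n$ for $z_0=\infty$ when $\E$ is a system of $C^{2+}$ Jordan curves. In the presence of arcs he proved an upper bound and conjectured that it is sharp. The circular arc shows that it is not \cite{TD,TY}. Residual polynomials on a circular arc $\Gamma$ were treated by Eichinger \cite{Eic}. Christiansen, Eichinger, Rubin, and Zinchenko \cite{CERZ} then proved that
\begin{equation}\label{cerz}
 \lim_{n\to\infty}\cW_n(\Gamma,w,z_0)=\frac1{k(z_0,z_0)}\exp\Bigl(\int\log w(x)\,\omega(z_0,dx)\Bigr)
\end{equation}
for $w=w_0\prod_j|x-x_j|^{s_j}$, where $w_0$ is Riemann integrable and bounded above and away from zero. Here $k$ is a reproducing kernel, recalled in Section~\ref{s:analysis}. Buchecker, Eichinger, and Zinchenko \cite[Conjecture 1.7]{BEZ} conjectured \eqref{cerz} for all $C^{1+}$ arcs and all weights, extending a conjecture of Christiansen, Simon, and Zinchenko \cite[Conjecture 3.4]{CSZ} for $w\equiv1$ and $z_0=\infty$.

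The closest earlier result is due to Buchecker, Eichinger, Rubin, and Wennman \cite{BERW}. They proved the latter conjecture, with asymptotics of the polynomials, for a single \emph{analytic} arc. They remark that their proof allows continuous weights, and they list the case of several arcs and curves as open. For one Jordan curve the limit is known for $C^{1+}$ curves with any weight \cite{BEZ}, and for piecewise Dini-smooth curves without a weight \cite{MRW}. For weights with many zeros on an interval, see \cite{AZ}.

We remove the restrictions on smoothness, on the number of components, on the weight, and on $z_0$. Our only geometric assumption is the following.
\begin{itemize}
\item[(A)] For each component of $\RS\setminus\Omega$, the conformal map of $\{|\zeta|>1\}$ onto its exterior has a derivative with finite nonzero nontangential limits almost everywhere.
\end{itemize}
Condition (A) holds whenever $\partial\Omega$ has finite length, since the derivatives then lie in $H^1$. Thus it holds for all finite unions of rectifiable arcs and curves, disjoint or not. By theorems of McMillan and Makarov, it is equivalent to absolute continuity of $\mu_\E$ with respect to length. See \cite{GM,Pom} for these facts.

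Under (A), $\Omega$ reaches $\mu_\E$-almost every point either from one side or from two opposite sides; precise definitions are in Section~\ref{s:sides}. We write $F_\pm$ for the corresponding boundary values of a function $F$, with $F_-:=0$ at one-sided points. Suppose that $w$ satisfies the \emph{Szeg\H{o} condition} $\int\log w\,d\mu_\E>-\infty$, and let $D$ be an outer function with $\log|D(z)|=\int\log w(x)\,\omega(z,dx)$. For a character $\chi$, let $\cA(\chi)$ consist of the analytic functions $F$ with character $\chi$ such that $FD$ is bounded and
\begin{equation}\label{constraint}
 w\,\bigl(|F_+|+|F_-|\bigr)\le1\qquad\mu_\E\text{-a.e.}
\end{equation}
Our main result, Theorem~\ref{t:main}, states that
\begin{equation}\label{intro-main}
 b^nR_n-F_{\chi_\E^n}\longrightarrow0\ \text{ locally uniformly},\qquad \cW_n\sim 1/F_{\chi_\E^n}(z_0),
\end{equation}
where $F_\chi$ is the unique element of $\cA(\chi)$ with the largest positive value at $z_0$. If the Szeg\H{o} condition fails, then $\cW_n\to0$. Unlike \cite{BERW}, we obtain no rate of convergence.

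It is natural to ask whether (A) can be dropped. It cannot, as a Julia set shows. What survives for arbitrary continua is boundedness: Theorem~\ref{t:bounded} gives an absolute constant $C$ such that
\begin{equation}\label{intro-bound}
 \cW_n(\E)\le C\qquad\text{for every continuum $\E$ and every }n\ge1 .
\end{equation}
Andrievskii \cite{And} proved the bound $O(\log n)$ in general and boundedness for quasiconformal arcs and curves, and recorded boundedness for a general continuum as an open question.

For one arc, the extremal problem \eqref{constraint} and its solution appear in \cite{BERW}, building on Widom's two-term approximation. The measures dual to \eqref{tn} that we use are the classical extremal signatures \cite{RS}, which also play a central role in \cite{BEZ,BERW}. Our argument differs in that it constructs neither trial polynomials nor trial measures. Instead we pass to the limit in the extremal objects themselves. The upper bound uses high derivatives of a Cauchy transform, in the manner of the Post--Widder inversion formula. The lower bound is an asymptotic version of Visser's inequality $|a_0|+|a_n|\le\max_{|z|=1}|\sum_{k=0}^n a_kz^k|$ \cite{Vis}.

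\subsection{Outline}
In Section~\ref{s:connected} we apply Theorem~\ref{t:main} to connected sets, derive the conjectures above, and give the counterexample. Section~\ref{s:geometry} contains the geometric estimates. In Section~\ref{s:dual} we study the dual problem and prove \eqref{intro-bound}. Section~\ref{s:main} completes the proof of \eqref{intro-main}. Sections \ref{s:geometry}--\ref{s:main} do not depend on Section~\ref{s:connected}.

\section{Residual polynomials on connected sets}\label{s:connected}

\subsection{Main result}
Write $\omega=\omega(z_0,\cdot)=\omega_++\omega_-$ for the splitting of harmonic measure into the contributions of the two sides, and put $p_\pm:=d\omega_\pm/d\omega$. Then $p_++p_-=1$. Almost everywhere, $p_-=0$ at one-sided points and $0<p_\pm<1$ at two-sided points. We set $0\log0=0$.

\begin{theorem}\label{t:connected}
Let $\E$ be a continuum satisfying \textup{(A)}, let $w$ be a weight, and let $z_0\in\Omega$. Then
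\begin{equation}\label{entropy}
 \lim_{n\to\infty}\cW_n(\E,w,z_0)=\exp\Bigl(\int\bigl(\log w-p_+\log p_+-p_-\log p_-\bigr)\,d\omega\Bigr).
\end{equation}
If $w$ satisfies the Szeg\H{o} condition, then $b^nR_n$ converges locally uniformly in $\Omega$ to the outer function $F$ with $|F_\pm|=p_\pm/w$ and $F(z_0)>0$.
\end{theorem}

\subsection{Proof of Theorem \ref{t:connected}}
If the Szeg\H{o} condition fails, both sides of \eqref{entropy} vanish, by Theorem~\ref{t:main}. Suppose that it holds. As $\Omega$ is simply connected, there is only the trivial character. The function $F$ exists because $\int|\log p_\pm|\,d\omega_\pm=\int p_\pm|\log p_\pm|\,d\omega<\infty$, and it belongs to $\cA(1)$. For any $G\in\cA(1)$, Jensen's inequality and \eqref{constraint} give
\[
 \log\frac{|G(z_0)|}{F(z_0)}\le\int\sum_{\pm}p_\pm\log\frac{w|G_\pm|}{p_\pm}\,d\omega
 \le\int\log\bigl(w|G_+|+w|G_-|\bigr)\,d\omega\le0,
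\]
where terms with $p_-=0$ are omitted. Hence $F$ is the extremal function. The right-hand side of \eqref{entropy} equals $1/F(z_0)$, so Theorem~\ref{t:main} gives both claims.\qed

\subsection{Analysis of the limit}\label{s:analysis}
Let $\E$ be a rectifiable Jordan arc. The kernel $k$ in \eqref{cerz} is determined on the diagonal by
\[
 \frac1{k(z_0,z_0)}=\inf\Bigl\{\int\bigl(|G_+|^2+|G_-|^2\bigr)d\omega: G\in H^2(\Omega),\ G(z_0)=1\Bigr\}.
\]
The integral equals $\sum_\pm\int|G_\pm|^2p_\pm^{-1}d\omega_\pm$. By Szeg\H{o}'s theorem in the disk, the infimum is therefore $\exp(-\sum_\pm\int p_\pm\log p_\pm\,d\omega)$. So \eqref{cerz} holds for every rectifiable arc and every weight. This proves the conjectures of \cite{BEZ} and \cite{CSZ}.

The weights of \cite{CERZ} are covered as well. A bounded function $w\geq0$ can be replaced by its upper semicontinuous envelope without changing $\|wP\|_\E$, and for Riemann integrable $w$ this changes $w$ only on a null set. If some $s_j<0$, then $\|wP\|_\E<\infty$ forces $P$ to be divisible by $q=\prod_{s_j<0}(z-x_j)^{\lceil -s_j\rceil}$. One then applies the theorem to $w|q|$ in degree $n-\deg q$, using that $\cW_n(\E,w,z_0)=\cW_{n-\deg q}(\E,w|q|,z_0)\exp(-\int\log|q|\,d\omega)$.

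Next take $w\equiv1$ and $z_0=\infty$. By \eqref{entropy}, $\lim\cW_n(\E)$ exists and lies in $[1,2]$. It equals $1$ exactly when almost every point is one-sided, and so for every rectifiable Jordan curve. It equals $2$ exactly when $p_+=p_-$ almost everywhere. If $\E$ consists of finitely many analytic arcs and has connected complement, then $2\pi\,d\omega_\pm=(\partial g/\partial n_\pm)\,|dz|$. Thus for such a continuum $\cW_n(\E)\to2$ if and only if $\partial g/\partial n_+=\partial g/\partial n_-$, that is, if and only if $\E$ has the $S$-property. This confirms the connection proposed in \cite{CER,CERZ}.

Finally, we show that (A) cannot be omitted. Let $\E$ be the filled Julia set of $f(z)=z^2-\frac12$. It has capacity $1$ and is bounded by a Jordan curve \cite{CG}, so \eqref{entropy} would predict the limit $1$. We have $\E=-\E$ and $f(\E)=\E$. If $P$ is monic of degree $2n$, its even part is $Q\circ f$ with $Q$ monic of degree $n$, and $\|Q\|_\E=\|Q\circ f\|_\E\le\|P\|_\E$. Hence $\cW_{2n}(\E)\ge\cW_n(\E)$. The fixed point $(1+\sqrt3)/2$ of $f$ and its negative lie in $\E$, so
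\[
 \cW_{2^j}(\E)\ge\cW_1(\E)\ge(1+\sqrt3)/2>1\qquad\text{for all }j .
\]

\section{The boundary in Green coordinates}\label{s:geometry}

Condition (A) is not assumed in this section. We start with a standard description of $\Omega$ near its boundary, obtained by mapping $\Omega$ onto a domain bounded by analytic curves. For small $y_0>0$, the set $\Omega_0:=\{z\in\Omega:g(z)<y_0\}$ stays away from $z_0$ and from the finitely many critical points of $g$. It consists of one annulus for each component of $\RS\setminus\Omega$. The $j$th annulus is the image of a cylinder $\{\theta+iy:\theta\in\R/\ell_j\Z,\ 0<y<y_0\}$ under a conformal map $\psi$. For a suitable branch of $b$ on the covering strip,
\begin{equation}\label{coords}
 b(\psi(s))=e^{is},\qquad g(\psi(s))=\Im s,\qquad \beta(\psi(s))\psi'(s)=i,\quad\text{where }\beta:=b'/b .
\end{equation}
Let $X$ be the disjoint union of the circles $\R/\ell_j\Z$. Its length is $2\pi$, and $d\theta/2\pi$ on $\{g=y\}$ is the harmonic measure of $\{g>y\}$ at $\infty$. The map $\psi$ has nontangential limits $\psi(\theta)$ almost everywhere on $X$. The measure $\omega(z,\cdot)$ is the image under $\psi$ of $\pi_z(\theta)\,d\theta$, where $\pi_z$ is positive and continuous. For a function $F$ on $\Omega$ we write $F(\theta)$ for the boundary value of $F\circ\psi$. In particular, $|D(\theta)|=w(\psi(\theta))$ almost everywhere.

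Let $X_*\subset X$ be the Borel set where $\psi'$ has a finite nonzero nontangential limit $\psi'(\theta)$. By Schwarz reflection, $\psi$ differs from the conformal maps in (A) by a change of variable that is analytic and nonsingular across $X$. So (A) says that $X_*$ has full measure.

We use the basic theory of Hardy spaces \cite{Dur} on the cylinders, near $y=0$, for analytic functions with periodic modulus. A nonzero function in $H^p$, $p>0$, has nontangential limits with integrable logarithm. It is of Smirnov class, meaning that the logarithm of its modulus is majorized by the Poisson integral of the boundary values. A Smirnov class function with integrable boundary values lies in $H^1$, and then converges to these values in $L^1(X)$ as $y\to0$.

\subsection{An estimate on level curves}
Fix $y_1>0$ with $4y_1<\min\{y_0,\min_j\ell_j\}$. For $0<\delta\le y_1$ put
\[
 z(\theta):=\psi(\theta+i\delta),\qquad d(\theta):=\delta\,|\psi'(\theta+i\delta)| .
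\]
The constants $c,C>0$ below are independent of $\delta$ and $\theta$.

\begin{lemma}\label{l:koebe}
We have $c\delta^5\le d(\theta)\le4\dist(z(\theta),\E)\le C$. If $|\theta'-\theta|\le y_1$, then
\begin{equation}\label{growth}
 |z(\theta')-z(\theta)|\le C\bigl(1+|\theta'-\theta|/\delta\bigr)^9d(\theta).
\end{equation}
If $\delta\le y\le2\delta$, then $d(\theta)/16\le\delta|\psi'(\theta+iy)|\le16\,d(\theta)$.
\end{lemma}

\begin{proof}
For $y\le2y_1$, the map $\psi$ is univalent in the disk of radius $y$ about $\theta+iy$. Koebe's theorems give $d(\theta)\le4\dist(z(\theta),\E)$ and $|\psi''/\psi'|(\theta+iy)\le4/y$. Integrating the latter inequality vertically gives the last claim, and also $|\psi'(\theta+i\delta)|\ge(\delta/y_1)^4|\psi'(\theta+iy_1)|$. For \eqref{growth}, go from $\theta+i\delta$ up to height $y=\delta+|\theta'-\theta|$, then across, and then down to $\theta'+i\delta$. This path has length at most $3y$, and on it $|\psi'|\le e^4(y/\delta)^8d(\theta)/\delta$.
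\end{proof}

The next estimate is what allows us to dispense with smoothness.

\begin{proposition}\label{p:packing}
For every finite positive measure $m$ on $\E$ and $0<\delta\le y_1$,
\[
 \int_X\biggl(\frac1\delta\int\Bigl(\frac{d(\theta)}{|z(\theta)-t|}\Bigr)^4dm(t)\biggr)^{1/2}d\theta\le C\,m(\E)^{1/2}.
\]
If $\E$ is connected, then one can take $y_1=1$, and $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Put $\varrho(\theta,t):=d(\theta)+|z(\theta)-t|$ and $\kappa(\theta,t):=(d(\theta)/\varrho(\theta,t))^4$. Define
\[
 U(\theta):=\frac1\delta\int\kappa(\theta,t)\,dm(t),\qquad V(\theta):=\frac1\delta\int_X\kappa\bigl(\theta,z(\theta')\bigr)\,d\theta' .
\]
Since $\varrho(\theta,t)\le5|z(\theta)-t|$ for $t\in\E$, it suffices to bound $\int U^{1/2}d\theta$. We claim that
\begin{equation}\label{claim}
 \frac1\delta\int_XV(\theta)^{-1/2}\kappa(\theta,t)\,d\theta\le C\qquad\text{for all }t\in\E\cup z(X).
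\end{equation}

Fix $t$, and let $\rho:=\min_\theta\varrho(\theta,t)$ be attained at $\theta_*$. Given $\theta\in X$, write $R=\varrho(\theta,t)\ge\rho$. Since $R\le C$ and $\rho\ge d(\theta_*)\ge c\delta^5$, we can fix a small $c_1>0$ such that $c_1\delta(R/\rho)^{1/9}\le y_1$ always holds. If $|\theta'-\theta_*|\le c_1\delta(R/\rho)^{1/9}$, then \eqref{growth} gives $|z(\theta')-z(\theta_*)|\le CR$. Consequently,
\[
 \varrho(\theta,z(\theta'))\le R+|t-z(\theta_*)|+|z(\theta_*)-z(\theta')|\le CR .
\]
Integrating over these $\theta'$ gives $V(\theta)\ge c\,(d(\theta)/R)^4(R/\rho)^{1/9}$. With $\epsilon=1/18$, it follows that
\[
 V(\theta)^{-1/2}\kappa(\theta,t)\le C\,d(\theta)^2\rho^{\epsilon}R^{-2-\epsilon}.
\]
By Lemma~\ref{l:koebe}, $d(\theta)^2/\delta\le C\int_\delta^{2\delta}|\psi'(\theta+iy)|^2dy$, and $\rho+|\psi(\theta+iy)-t|\le CR$ for these $y$. As $\psi$ is injective, the left-hand side of \eqref{claim} is at most
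\[
 C\int_\C\frac{\rho^\epsilon\,dA(\zeta)}{(\rho+|\zeta-t|)^{2+\epsilon}},
\]
where $dA$ is area measure. This integral is finite and independent of $\rho$ and $t$, which proves \eqref{claim}.

Now take $t=z(\theta')$ in \eqref{claim} and integrate over $\theta'\in X$. This gives $\int V^{1/2}d\theta\le C$. Integrating \eqref{claim} against $m$ gives $\int UV^{-1/2}d\theta\le Cm(\E)$. By the Cauchy--Schwarz inequality,
\[
 \int U^{1/2}d\theta\le\Bigl(\int UV^{-1/2}d\theta\Bigr)^{1/2}\Bigl(\int V^{1/2}d\theta\Bigr)^{1/2}\le Cm(\E)^{1/2}.
\]

If $\E$ is connected, we may scale so that $\Cp(\E)=1$. Then $\psi(s)$ is the exterior Riemann map evaluated at $e^{-is}$, and we can take $y_0=5$ and $y_1=1$. The constants above depend only on $\min_\theta|\psi'(\theta+i)|$ and $\diam\{g\le2\}$. The classical distortion theorems bound these below and above, respectively, by absolute constants.
\end{proof}

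\subsection{One-sided and two-sided points}\label{s:sides}
We localize by means of the usual sawtooth regions. Small subsets of $X$ are identified with subsets of the real boundary line of a covering strip.

\begin{definition}
Let $0<\eta<1/4$. A Borel set $A\subset X_*$ is \emph{$\eta$-flat} if there are $a\neq0$ and $0<r<y_0$ such that $\diam A\le r$ and $|\psi'-a|\le\eta|a|$ on
\[
 T:=\{x+iy:\ \eta\dist(x,A)<y<r\}.
\]
\end{definition}

Borel subsets of $\eta$-flat sets are $\eta$-flat. Letting $a$ and $r$ run through countable dense sets, we see that for each $\eta$ the set $X_*$ is a countable disjoint union of $\eta$-flat sets. Put
\[
 J_M:=\int_\R\frac{dx}{(1+x^2)^{M/2}},\qquad \gamma_\eta:=\frac{1+\eta}{(1-\eta)(1-2\eta)} .
\]

\begin{lemma}\label{l:flat}
Let $A$ be $\eta$-flat and $M\ge4$.
\begin{enumerate}
\item[(a)] The restriction of $\psi$ to $T\cup A$ extends to a homeomorphism $\Psi$ of $\C$ with
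\[
 |\Psi(s)-\Psi(s')-a(s-s')|\le2\eta|a|\,|s-s'| .
\]
\item[(b)] The function $I_\delta(t):=\delta^{-1}\int_A(d(\theta)/|z(\theta)-t|)^Md\theta$ satisfies
\[
 \limsup_{\delta\to0}\ \sup_{t\in\E}I_\delta(t)\le\gamma_\eta^MJ_M .
\]
Moreover, $I_\delta\to0$ uniformly on sets at positive distance from $\psi(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The lower boundary of $T$ is an $\eta$-Lipschitz graph over an interval. So any $s,s'\in T$ are joined in $T$ by a path of length at most $2|s-s'|$. Hence $\psi(s)/a-s$ is $2\eta$-Lipschitz on $T\cup A$. Extend it to $\C$ with the same constant, by Kirszbraun's theorem. The resulting map $\Psi$ is a homeomorphism of $\C$ by the contraction principle.

(b) Let $t\in\E$ and $\tau=\Psi^{-1}(t)$. Then $\tau\notin T$, since $\psi(T)\subset\Omega$. For $\theta\in A$ and $\delta<r/2$ we have
\[
 \frac{d(\theta)}{|z(\theta)-t|}\le\frac{1+\eta}{1-2\eta}\,\frac{\delta}{|\theta+i\delta-\tau|}.
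\]
If $\Im\tau\ge r$, this gives $I_\delta(t)\le C\delta^{M-1}$. Otherwise $\Im\tau\le\eta|x|$ for every $\theta\in A$, where $x=\theta-\Re\tau$. Then
\[
 |\theta+i\delta-\tau|\ge\bigl|x+i\max\{\delta-\eta|x|,0\}\bigr|\ge(1-\eta)|x+i\delta|,
\]
and so $I_\delta(t)\le\gamma_\eta^MJ_M$. The last claim holds because $d(\theta)$ and $|z(\theta)-\psi(\theta)|$ are $O(\delta)$ uniformly on $A$.
\end{proof}

Let $X_2$ be the set of $\theta\in X_*$ for which $\psi(\theta)=\psi(\theta')$ for some other $\theta'\in X_*$, and let $X_1:=X_*\setminus X_2$.

\begin{lemma}\label{l:sigma}
For $\theta\in X_2$ the point $\theta'=:\sigma(\theta)$ is unique. The set $X_2$ is a countable disjoint union of Borel sets on each of which the involution $\sigma$ is decreasing and bi-Lipschitz.
\end{lemma}

\begin{proof}
Let $\theta\in X_*$ and $\Im(v/\psi'(\theta))>0$. Apply Lemma~\ref{l:flat}(a) with $A=\{\theta\}$, $a=\psi'(\theta)$, and $\eta$ small. It shows that for small $\epsilon>0$ the point $\psi(\theta)+\epsilon v$ is the image of a point of the cylinder within $O(\epsilon)$ of $\theta$. Since $\psi$ is injective on the cylinders, two points $\theta\ne\theta'$ with the same image must have disjoint half-planes of such directions $v$. Hence $\psi'(\theta)/\psi'(\theta')<0$, and there is no third point.

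Partition $X_*$ into $\eta$-flat sets with $\eta=1/100$. On each of them $\psi$ is bi-Lipschitz. For distinct pieces $A,A'$, the set $A\cap\psi^{-1}(\psi(A'))$ is Borel, and on it $\sigma=(\psi|_{A'})^{-1}\circ\psi$ is bi-Lipschitz. These sets partition $X_2$. The difference quotients of $\sigma$ on such a set are real. By Lemma~\ref{l:flat}(a), they differ from the negative number $\psi'(\theta)/\psi'(\sigma(\theta))$ by a factor within $1/10$ of $1$. So they are negative.
\end{proof}

In particular, $\sigma$ preserves null sets. Extending $\sigma$ from each piece to a Lipschitz function on $\R$, we obtain a derivative $\sigma'<0$ almost everywhere on $X_2$, for which the change of variables formula holds.

The points of $\psi(X_1)$ are called \emph{one-sided} and those of $\psi(X_2)$ \emph{two-sided}. Choose a Borel set $Y\subset X_2$ containing exactly one point of each pair $\{\theta,\sigma(\theta)\}$, and put $X_+=X_1\cup Y$ and $X_-=\sigma(Y)$. Then $\psi$ is injective on $X_+$ and on $X_-$. We define $F_\pm(\psi(\theta)):=F(\theta)$ for $\theta\in X_\pm$, and let $\omega_\pm$ be the image under $\psi$ of $\pi_{z_0}d\theta$ restricted to $X_\pm$. None of our statements depends on the choice of $Y$.

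For a Jordan curve, $X_2$ is empty. For a rectifiable Jordan arc, $\psi$ is absolutely continuous on $X$ with $\psi'\ne0$ almost everywhere, so a set is null exactly when its image has zero length. Hence $X_2$ has full measure, and we recover the usual two sides of the arc.

\section{The dual problem}\label{s:dual}

For each $n$ there is a complex measure $\nu_n$ on $\E$, of total variation at most $1$, such that $\lambda_n:=w\nu_n$ satisfies
\begin{equation}\label{dual}
 \int P\,d\lambda_n=t_nP(z_0),\qquad P\in\cP_n .
\end{equation}
Indeed, the functionals $P\mapsto aP(x)$ with $x\in\E$ and $|a|\le w(x)$ form a compact set, because $w$ is upper semicontinuous. Its convex hull is compact and has support function $\|wP\|_\E$. Since $t_n|P(z_0)|\le\|wP\|_\E$, the hull contains $P\mapsto t_nP(z_0)$.

Define
\[
 f_n(z):=\int\frac{d\lambda_n(t)}{z-t}-\frac{t_n}{z-z_0},\qquad H_n:=b^{-n}f_n,
\]
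where the term with $z_0$ is omitted if $z_0=\infty$. By \eqref{dual}, at infinity $f_n=O(z^{-n-2})$ if $z_0\neq\infty$, and $f_n=t_nz^{-n-1}+O(z^{-n-2})$ if $z_0=\infty$. In both cases the differential $H_n\,dz$ has character $\chi_\E^{-n}$ and is holomorphic in $\Omega$, apart from an at most simple pole at $z_0$ with residue $-\cW_n$.

We estimate $H_n$ through derivatives of $f_n$, whose kernels decay faster than the Cauchy kernel. For an integer $M\ge4$ put
\[
 G_{n,M}:=\frac{b^{-n}f_n^{(M-1)}}{(n\beta)^{M-1}},\qquad h_{n,M}:=(G_{n,M}\circ\psi)\,\psi' .
\]
By \eqref{coords}, $|h_{n,M}|=|G_{n,M}/\beta|\circ\psi$. For $1/n\le\delta\le\min\{M/n,y_1\}$, differentiation under the integral sign gives
\begin{equation}\label{pointwise}
 |h_{n,M}(\theta+i\delta)|\le\frac{e^{n\delta}(M-1)!}{(n\delta)^{M-1}}\cdot\frac1\delta\int\Bigl(\frac{d(\theta)}{|z(\theta)-t|}\Bigr)^Md|\lambda_n|(t)+\epsilon_n .
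\end{equation}
Here $\epsilon_n=0$ if $z_0=\infty$, and otherwise $\epsilon_n=C_Mnt_n$. In the latter case some polynomial $q$ has $\|q\|_\E<|q(z_0)|$, so $t_n$ decays exponentially and $\epsilon_n\to0$. Since $d(\theta)\le4|z(\theta)-t|$ for $t\in\E$, Proposition~\ref{p:packing} yields
\begin{equation}\label{half}
 \int_X|h_{n,M}(\theta+iM/n)|^{1/2}\,d\theta\le C_M\qquad\text{for large }n .
\end{equation}

\subsection{Bounds for arbitrary continua}

\begin{lemma}\label{l:normal}
The functions $|H_n|$ are bounded locally uniformly in $\Omega\setminus\{z_0\}$, and $\sup_n\cW_n<\infty$. For every $M\ge4$, $G_{n,M}-H_n\to0$ locally uniformly in $\Omega_0$.
\end{lemma}

\begin{proof}
Let $a=z_0$ if $z_0\ne\infty$, and let $a$ be a point of $\E$ otherwise. Then $(z-a)H_n$ is analytic in $\Omega$, with modulus $\cW_n$ at $z_0$. By Lemma~\ref{l:koebe}, $|f_n|\le Cn^5$ on $\{g=1/n\}$. The maximum principle gives the crude bound
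\begin{equation}\label{crude}
 |(z-a)H_n(z)|\le Cn^5\qquad\text{on }\{g\ge1/n\}.
\end{equation}

Since $\beta(z)\sim-1/z$ at infinity, $G_{n,4}/\beta$ is analytic there. Its poles lie in the finite set $Z\subset\C$ formed by the critical points of $g$ and, if it is finite, the point $z_0$. Their orders are bounded independently of $n$. So for a fixed large $N$, the function
\[
 |G_{n,4}/\beta|^{1/2}\exp\Bigl(-N\sum_{\zeta\in Z}g_\Omega(\cdot,\zeta)\Bigr)
\]
is subharmonic in $\Omega$. By \eqref{half}, its least harmonic majorant in $\{g>4/n\}$ is at most $C$ at infinity. Harnack's inequality now shows that $|G_{n,4}|$ is bounded locally uniformly in $\Omega_0$.

Leibniz's rule applied to $f_n=b^nH_n$ gives
\begin{equation}\label{leibniz}
 G_{n,M}=H_n+\frac1n\sum_{j=0}^{M-1}a_{n,j}H_n^{(j)}\qquad\text{in }\Omega_0,
\end{equation}
with coefficients $a_{n,j}$ that are locally bounded, uniformly in $n$. Take $M=4$. If $K\subset K'\subset\Omega_0$ are compact and $K$ lies in the interior of $K'$, Cauchy's estimates give
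\[
 \sup_K|H_n|\le C+\frac Cn\sup_{K'}|H_n| .
\]
Using this five times together with \eqref{crude}, we find that $|H_n|$ is bounded locally uniformly in $\Omega_0$. By the maximum principle, $|(z-a)H_n|$ is bounded locally uniformly in $\Omega$. This proves the first two claims, and the last follows from \eqref{leibniz}.
\end{proof}

\begin{theorem}\label{t:bounded}
There is an absolute constant $C$ such that $\cW_n(\E)\le C$ for every continuum $\E$ and every $n\ge1$. If $\E$ is any finite union of continua, $w$ is a weight, and $z_0\in\Omega$, then $\sup_n\cW_n(\E,w,z_0)<\infty$.
\end{theorem}

\begin{proof}
The second claim is part of Lemma~\ref{l:normal}. Let $\E$ be connected, $w\equiv1$, and $z_0=\infty$. Then $g$ has no critical points, so $G_{n,4}/\beta$ is analytic in $\Omega$. Its modulus at infinity is $(n+1)(n+2)(n+3)n^{-3}\cW_n(\E)\ge\cW_n(\E)$. The sub-mean value inequality gives
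\[
 \cW_n(\E)^{1/2}\le\frac1{2\pi}\int_X|h_{n,4}(\theta+i/n)|^{1/2}\,d\theta .
\]
By \eqref{pointwise} with $\delta=1/n$ and Proposition~\ref{p:packing} with $m=|\lambda_n|$, the right-hand side is bounded by an absolute constant.
\end{proof}

\subsection{Passing to the limit}
By Lemma~\ref{l:normal}, every sequence of degrees tending to infinity has a subsequence along which
\begin{equation}\label{subseq}
 \cW_n\to W,\qquad H_n\to H,\qquad |\nu_n|\to m .
\end{equation}
The second limit is locally uniform away from the points over $z_0$. The third is weak-star, and $m(\E)\le1$. The differential $H\,dz$ is holomorphic apart from an at most simple pole at $z_0$ with residue $-W$. Put $h:=(H\circ\psi)\psi'$.

\begin{proposition}\label{p:dual}
The function $h$ belongs to $H^{1/2}$. For every Borel set $A\subset X_*$ on which $\psi$ is injective,
\begin{equation}\label{dualbound}
 \int_A\frac{|h(\theta)|}{w(\psi(\theta))}\,d\theta\le2\pi,
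\end{equation}
with the convention $0/0=0$.
\end{proposition}

\begin{proof}
All limits in $n$ are taken along the subsequence \eqref{subseq}. Fix $M\ge4$, and let $u_n(\theta):=|h_{n,M}(\theta+iM/n)|^{1/4}$. We first show that $h\in H^{1/2}$ and that
\begin{equation}\label{fatou}
 \int_K|h|\,d\theta\le\liminf_n\int_Ku_n^4\,d\theta\qquad\text{for every Borel set }K\subset X .
\end{equation}
By \eqref{half}, we may pass to a further subsequence that realizes the lower limit and along which $u_n\to u$ weakly in $L^2(X)$. For $v\in L^2(X)$, let $Sv$ be the Poisson integral on the cylinders $0<y<y_1$ with data $v$ at $y=0$ and $0$ at $y=y_1$. The function $|h_{n,M}(s+iM/n)|^{1/4}$ is subharmonic there, and by Lemma~\ref{l:normal} it is uniformly bounded on $y=y_1$. It is therefore at most $Su_n+Cy$. Since $h_{n,M}\to h$ locally uniformly, we obtain $|h|^{1/4}\le Su+Cy$. Hence $h\in H^{1/2}$ and $|h|^{1/4}\le u$ almost everywhere on $X$. Now \eqref{fatou} follows from the weak lower semicontinuity of the convex functional $v\mapsto\int_K|v|^4d\theta$.

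Next let $K$ be compact and $\eta$-flat, and let $N$ be a compact neighborhood of $\psi(K)$. For $\delta=M/n$, the constant in \eqref{pointwise} is $c_M:=e^MM!/M^M$. Combining \eqref{fatou}, \eqref{pointwise}, Fubini's theorem, and Lemma~\ref{l:flat}(b), we get
\[
 \int_K|h|\,d\theta\le c_MJ_M\gamma_\eta^M\limsup_n\int_{N\cap\E}w\,d|\nu_n|\le c_MJ_M\gamma_\eta^M\int_{N\cap\E}w\,dm .
\]
The last step uses that $w1_N$ is upper semicontinuous. Shrinking $N$, we can replace $N\cap\E$ by $\psi(K)$.

Now let $A$ be as in the statement, and let $B\subset\E$ be a Borel set. Up to a null set, $A\cap\psi^{-1}(B)$ is a countable disjoint union of compact $\eta$-flat sets. Their images are disjoint subsets of $B$. Summing over them gives
\[
 \int_{A\cap\psi^{-1}(B)}|h|\,d\theta\le c_MJ_M\gamma_\eta^M\int_Bw\,dm .
\]
Let first $\eta\to0$ and then $M\to\infty$. Since $c_M\sim\sqrt{2\pi M}$ and $J_M\sim\sqrt{2\pi/M}$, the constant tends to $2\pi$. Thus the image of $1_A|h|\,d\theta$ under $\psi$ is at most $2\pi w\,dm$. This implies \eqref{dualbound}.
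\end{proof}

\section{Szeg\H{o}--Widom asymptotics}\label{s:main}

\subsection{Limits of weighted polynomials}
We show that the constraint $\|wP\|_\E\le1$ becomes \eqref{constraint} in the limit. We need a Riemann--Lebesgue lemma that is uniform over bounded analytic functions.

\begin{lemma}\label{l:osc}
Let $v_n$ be analytic with $|v_n|\le1$ in the strip $0<\Im s<y_0$. Let $\tau:\R\to\R$ be Lipschitz, and let $\varphi\in L^1(\R)$ vanish almost everywhere outside $\{\tau'>0\}$. Then
\[
 \int_\R v_n(\theta)e^{in\tau(\theta)}\varphi(\theta)\,d\theta\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Moving the contour to $\Im x=ny_1$ shows that $\int_\R v_n(\theta+x/n)(x+i)^{-2}dx=O(1/n)$, uniformly in $\theta$. Multiply by $e^{in\tau(\theta)}\varphi(\theta)$, integrate, and translate $\theta$. This gives
\[
 \int_\R\int_\R v_n(\theta)\,e^{in\tau(\theta-x/n)}\varphi(\theta-x/n)\,d\theta\,\frac{dx}{(x+i)^2}\longrightarrow0 .
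\]
For fixed $x$, the functions $e^{in(\tau(\theta-x/n)-\tau(\theta))}\varphi(\theta-x/n)$ have norm $\|\varphi\|_1$ and converge in $L^1$ to $e^{-ix\tau'}\varphi$. Moreover, $\int_\R e^{-iax}(x+i)^{-2}dx=-2\pi ae^{-a}$ for $a>0$. By dominated convergence in $x$, the assertion holds with $\tau'e^{-\tau'}\varphi$ in place of $\varphi$. Such functions are dense in $L^1(\{\tau'>0\})$, and the functionals in question have norm at most $1$.
\end{proof}

\begin{proposition}\label{p:primal}
Assume \textup{(A)} and the Szeg\H{o} condition. Let $P_n\in\cP_n$ with $\|wP_n\|_\E\le1$. Then $|b^nP_nD|\le1$ in $\Omega$. If $\chi_\E^n\to\chi$ and $b^nP_n\to F$ locally uniformly along a subsequence, then $F\in\cA(\chi)$.
\end{proposition}

\begin{proof}
By subharmonicity, $\log|b^nP_n|(z)\le\int\log|P_n(x)|\,\omega(z,dx)\le-\log|D(z)|$. Hence $|FD|\le1$, which gives \eqref{constraint} at one-sided points. Clearly $F$ has character $\chi$. It remains to treat a piece $A\subset X_2$ from Lemma~\ref{l:sigma}. We regard $A$ and $\sigma(A)$ as subsets of the boundary lines of covering strips.

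Fix a branch of $D\circ\psi$ on each strip, and put $v_n(s):=e^{ins}P_n(\psi(s))D(\psi(s))$. Then $|v_n|\le1$. Along a further subsequence, $v_n\to v$ locally uniformly, where $|v|=|FD|\circ\psi$. The boundary values then converge weak-star in $L^\infty(\R)$. Let $q_n(\theta):=(wP_n)(\psi(\theta))$. We have
\[
 |q_n|\le1,\qquad q_n\circ\sigma=q_n,\qquad q_n(\theta)e^{in\theta}=\xi(\theta)v_n(\theta),
\]
where $\xi(\theta)=w(\psi(\theta))/D(\theta)$ is unimodular and independent of $n$. Therefore, weak-star in $L^\infty(A)$,
\begin{equation}\label{two}
 q_ne^{in\theta}\to\alpha_1:=\xi v,\qquad q_ne^{in\sigma(\theta)}\to\alpha_2:=(\xi v)\circ\sigma .
\end{equation}
Here $|\alpha_1|+|\alpha_2|=\bigl(w(|F_+|+|F_-|)\bigr)\circ\psi$.

Let $j\ge1$. The function $j(\theta-\sigma(\theta))$ has positive derivative almost everywhere on $A$, and also on $\sigma(A)$. Apply Lemma~\ref{l:osc} to $v_n$ on $A$, to $v_n$ on $\sigma(A)$ after a change of variables, and to the constant function $1$. We obtain, weak-star in $L^\infty(A)$,
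\begin{equation}\label{three}
 q_ne^{in\theta}e^{inj(\theta-\sigma)}\to0,\qquad q_ne^{in\sigma}e^{inj(\sigma-\theta)}\to0,\qquad e^{\pm inj(\theta-\sigma)}\to0 .
\end{equation}

Choose measurable unimodular functions $\epsilon_1,\epsilon_2$ on $A$ with $\epsilon_l\alpha_l=|\alpha_l|$, and put $\zeta_n:=\epsilon_2\overline{\epsilon_1}e^{in(\sigma-\theta)}$. For $0<r<1$, the Poisson kernel $\Pi_r(\zeta)=\sum_{j\in\Z}r^{|j|}\zeta^j$ is positive on the unit circle. So for every Borel set $B\subset A$,
\[
 \Bigl|\int_Bq_n\epsilon_1e^{in\theta}\,\Pi_r(\zeta_n)\,d\theta\Bigr|\le\int_B\Pi_r(\zeta_n)\,d\theta .
\]
The series converges uniformly, so we may pass to the limit term by term. By \eqref{three}, only $j=0,1$ contribute on the left and only $j=0$ on the right. With \eqref{two}, this gives $\int_B(|\alpha_1|+r|\alpha_2|)\,d\theta\le\int_Bd\theta$. Since $B$ and $r$ are arbitrary, $|\alpha_1|+|\alpha_2|\le1$ almost everywhere on $A$.
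\end{proof}

\subsection{The main theorem}
Let $\cG$ be the closure of $\{\chi_\E^n:n\ge1\}$ in the compact group of characters. By recurrence, each $\chi\in\cG$ is a limit of $\chi_\E^{n}$ along a sequence of degrees tending to infinity.

\begin{theorem}\label{t:main}
Let $\E$ be a finite union of continua satisfying \textup{(A)}, for instance a finite union of rectifiable Jordan arcs and curves. Let $w:\E\to[0,\infty)$ be upper semicontinuous, and let $z_0\in\Omega$.
\begin{enumerate}
\item[(a)] If $\int\log w\,d\mu_\E=-\infty$, then $\cW_n(\E,w,z_0)\to0$.
\item[(b)] Otherwise, for each $\chi\in\cG$ there is exactly one $F_\chi\in\cA(\chi)$ with
\[
 F_\chi(z_0)=\sup\{|F(z_0)|:F\in\cA(\chi)\}>0 .
\]
It depends continuously on $\chi$, and as $n\to\infty$,
\[
 b^nR_n-F_{\chi_\E^n}\longrightarrow0\ \text{ locally uniformly},\qquad \cW_n(\E,w,z_0)\,F_{\chi_\E^n}(z_0)\longrightarrow1 .
\]
\end{enumerate}
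In case \textup{(b)}, the set of limit points of the Widom factors is $\{1/F_\chi(z_0):\chi\in\cG\}$.
\end{theorem}

\begin{proof}
(a) Suppose that $W>0$ along a subsequence as in \eqref{subseq}. Then $H\not\equiv0$, so $\log|h|\in L^1(X)$. Applying \eqref{dualbound} to $X_+$ and $X_-$ shows that $|h|/(w\circ\psi)\in L^1(X)$. Since
\[
 -\log(w\circ\psi)\le\frac{|h|}{w\circ\psi}-\log|h| ,
\]
the Szeg\H{o} condition holds. This proves (a).

(b) Fix $\chi\in\cG$ and a sequence of degrees tending to infinity along which $\chi_\E^n\to\chi$. By Proposition~\ref{p:primal}, the functions $b^nR_n$ form a normal family. Let $F$ be any of their limit points along this sequence, and pass to a subsequence along which $b^nR_n\to F$ and \eqref{subseq} holds. Then $F\in\cA(\chi)$, and $WF(z_0)=1$ because $\cW_n\cdot(b^nR_n)(z_0)=1$. In particular $W>0$. The function $H$ has character $\chi^{-1}$.

We first show that $F$ is extremal. Let $A$ consist of $X_1$ and of one point from each pair $\{\theta,\sigma(\theta)\}$, chosen in a Borel way so that
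\[
 |h(\theta)|\ge|h(\sigma(\theta))|\,|\sigma'(\theta)|\qquad\text{for almost every }\theta\in A\cap X_2 .
\]
This is possible because $\sigma'(\sigma(\theta))\,\sigma'(\theta)=1$ almost everywhere. Let $\Lambda$ be the image under $\psi$ of $1_A|h|/(w\circ\psi)\,d\theta$. By Proposition~\ref{p:dual}, $\Lambda(\E)\le2\pi$.

Let $G\in\cA(\chi)$, and let $B\subset\E$ be a Borel set. By (A), $X\setminus A$ agrees with $\sigma(A\cap X_2)$ up to a null set. Changing variables on this set and using \eqref{constraint}, we find
\begin{equation}\label{measure}
 \int_{\psi^{-1}(B)}|Gh|\,d\theta\le\int_{A\cap\psi^{-1}(B)}\bigl((|G_+|+|G_-|)\circ\psi\bigr)\,|h|\,d\theta\le\Lambda(B).
\end{equation}
The function $(G\circ\psi)h$ is single-valued on the cylinders. It is of Smirnov class, since $GD$ is bounded, $D$ is outer, and $h\in H^{1/2}$. By \eqref{measure} it belongs to $H^1$. Apply the residue theorem to $GH\,dz$ in $\{g>y\}$, and let $y\to0$. We obtain
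\begin{equation}\label{residue}
 WG(z_0)=\frac1{2\pi}\int_XiGh\,d\theta,\qquad\text{so}\qquad W|G(z_0)|\le\frac{\Lambda(\E)}{2\pi}\le1 .
\end{equation}
Thus $|G(z_0)|\le F(z_0)$.

Next we prove uniqueness. Suppose that $G(z_0)=F(z_0)$. Then equality holds in \eqref{residue}. Hence $iGh\ge0$ almost everywhere, and by \eqref{measure} the image of $iGh\,d\theta$ under $\psi$ is exactly $\Lambda$. The same is true for $F$, so the image of $(F-G)h\,d\theta$ is zero. The differential $(F-G)H\,dz$ is single-valued and has no pole at $z_0$. Cauchy's formula in $\{g>y\}$, with $y\to0$, gives for finite $z\in\Omega\setminus\{z_0\}$
\[
 \bigl((F-G)H\bigr)(z)=\frac1{2\pi i}\int_X\frac{(F-G)(\theta)\,h(\theta)}{\psi(\theta)-z}\,d\theta=0 .
\]
Since $H\not\equiv0$, we conclude that $G=F$.

So $F_\chi$ exists and is unique, and every limit point $F$ equals $F_\chi$. We have proved that
\begin{equation}\label{along}
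 b^nR_n\to F_\chi\quad\text{whenever }n\to\infty\text{ and }\chi_\E^n\to\chi .
\end{equation}
To prove continuity, fix metrics for $\cG$ and for locally uniform convergence, and let $\chi_j\to\chi$ in $\cG$. By \eqref{along} there are $n_j\ge j$ such that $\chi_\E^{n_j}$ is within $1/j$ of $\chi_j$ and $b^{n_j}R_{n_j}$ is within $1/j$ of $F_{\chi_j}$. A second application of \eqref{along} gives $F_{\chi_j}\to F_\chi$.

Finally, compactness of $\cG$, continuity, and \eqref{along} imply that $b^nR_n-F_{\chi_\E^n}\to0$ along the full sequence. Evaluating at $z_0$ and using that $\cW_n$ is bounded gives the statements on the Widom factors.
\end{proof}

\end{document}
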